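\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath,mathtools,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{fact}[proposition]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}

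\begin{document}

\title{Realizing H\"older cocycles by CAT($-1$) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed, or convex cocompact, negatively curved manifold. We determine all the marked length spectra, up to scale, of geometric actions of $\Gamma$ on proper $\CAT(-1)$ spaces: they are exactly the periods of the symmetric expanding H\"older cocycles on $\partial\Gamma$. In particular, the symmetric length functions of every Anosov representation of $\Gamma$ come from $\CAT(-1)$ spaces. Likewise, the hitting measure of every symmetric finitely supported random walk on $\Gamma$ is equivalent to the Patterson--Sullivan measure of a $\CAT(-1)$ space, so the $\CAT(-1)$ analogue of the singularity conjecture fails for all such walks.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

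Patterson \cite{Pat} and Sullivan \cite{Sul} built their measures from the Busemann cocycle of hyperbolic space, and Bourdon \cite{Bou} and Roblin \cite{Rob} carried the theory over to $\CAT(-1)$ spaces. The boundary of a negatively curved group supports many other cocycles. They come from H\"older potentials, from Martin kernels of random walks and from Anosov representations. Ledrappier \cite{Led} set up the dictionary between H\"older cocycles, potentials, measure classes and cross ratios. More recently, Blayac--Canary--Zhu--Zimmer \cite{BCZZ,BCZZ2} showed that Patterson--Sullivan theory needs no metric space at all, only a cocycle with an expansion property and a Gromov product.

This leaves an inverse problem: which of these cocycles are Busemann cocycles of $\CAT(-1)$ spaces? There are three evident necessary conditions, namely H\"older regularity, symmetry and expansion. We prove that, for fundamental groups of convex cocompact negatively curved manifolds, they are also sufficient.

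\subsection{Main results}

\textbf{Throughout the paper, $X$ is a simply connected complete Riemannian manifold with sectional curvature in $[-b^2,-1]$, and $\Gamma\subset\mathsf{Isom}(X)$ is a non-elementary discrete group acting cocompactly on the convex hull $\Cc$ of its limit set.} We identify the limit set with $\partial\Gamma$. Examples include free groups, surface groups, fundamental groups of closed negatively curved manifolds and convex cocompact subgroups of rank one Lie groups.

A \emph{cocycle} is a continuous function $\sigma\colon\Gamma\times\partial\Gamma\to\Rb$ with $\sigma(\gamma_1\gamma_2,\xi)=\sigma(\gamma_1,\gamma_2\xi)+\sigma(\gamma_2,\xi)$. Two cocycles are \emph{cohomologous} if they differ by $f(\gamma\xi)-f(\xi)$ for a continuous function $f$. The \emph{period} of a loxodromic element $\gamma$ is $\ell_\sigma(\gamma):=\sigma(\gamma,\gamma^+)$.

\begin{definition}
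Fix a metric on the compactification $\Gamma\sqcup\partial\Gamma$. A cocycle $\sigma$ is
\begin{enumerate}
\item \emph{H\"older} if the functions $\sigma(\gamma,\cdot)$ are H\"older for a visual metric, with a common exponent;
\item \emph{symmetric} if $\ell_\sigma(\gamma)=\ell_\sigma(\gamma^{-1})$ for all loxodromic $\gamma$;
\item \emph{expanding} if there are numbers $\norm{\gamma}_\sigma$, tending to $+\infty$ as $\gamma$ leaves finite sets, such that for each $\epsilon>0$ the difference $\sigma(\gamma,\xi)-\norm\gamma_\sigma$ is bounded on $\{(\gamma,\xi):\dist(\xi,\gamma^{-1})>\epsilon\}$.
\end{enumerate}
\end{definition}

The last notion is that of \cite[Def.\,1.2 and Prop.\,3.2]{BCZZ}. The action on $\partial\Gamma$ may have a finite kernel, which is harmless since cocycles factor through the quotient.

A \emph{$\CAT(-1)$ model} of $\Gamma$ is a proper $\CAT(-1)$ space $Y$ with a proper cocompact isometric action of $\Gamma$. Its boundary is $\partial\Gamma$, and its Busemann cocycle is
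$$
\beta_Y(\gamma,\xi)=\lim_{y\to\xi}\dist(\gamma^{-1}o,y)-\dist(o,y).
$$
The periods of $\beta_Y$ are the translation lengths $\ell_Y(\gamma)$.

\begin{theorem}[see Section~\ref{sec:proofs}]\label{thm:main}
For a cocycle $\sigma\colon\Gamma\times\partial\Gamma\to\Rb$, the following are equivalent:
\begin{enumerate}
\item $\sigma$ is symmetric, expanding, and cohomologous to a H\"older cocycle.
\item There are $t>0$ and a $\CAT(-1)$ model $Y$ of $\Gamma$ such that $t\sigma$ is cohomologous to $\beta_Y$.
\end{enumerate}
In this case $\ell_Y=t\ell_\sigma$, and the Patterson--Sullivan measures of $\sigma$ and of $Y$ differ by a positive continuous density.
\end{theorem}

We deduce this from a statement about time changes. Let $\Fc\subset T^1X$ be the set of unit vectors whose two endpoints lie in $\partial\Gamma$. A \emph{potential} is a $\Gamma$-invariant H\"older function $P\colon\Fc\to(0,\infty)$ with $P(-v)=P(v)$. We write $\int_\gamma P$ for its integral over one period of the axis of $\gamma$.

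\begin{theorem}[see Section~\ref{sec:existence}]\label{thm:potential}
For every potential $P$ there are $t>0$ and a $\CAT(-1)$ model $Y$ of $\Gamma$ such that
$$
\ell_Y(\gamma)=t\int_\gamma P
$$
for all loxodromic $\gamma\in\Gamma$. Moreover, the geodesic flow of $Y$ is equivariantly conjugate to the geodesic flow on $\Fc$ run at speed $1/(tP)$.
\end{theorem}

The potential need not be close to a constant, and the equality of lengths is exact.

\begin{remark}
The scale $t$ cannot be prescribed, since the critical exponent of a $\CAT(-1)$ model is at least the topological dimension of $\partial\Gamma$. Some hypothesis on $\Gamma$ is needed too: the preprint \cite{OAI} constructs a hyperbolic group with no geometric $\CAT(0)$ action. Our argument uses the Riemannian structure of $X$, and we do not know whether it suffices that $\Gamma$ have one $\CAT(-1)$ model. The space $Y$ is locally compact, but we do not claim that it is finite dimensional.
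\end{remark}

\subsection{Motivating examples}

The corollaries below are proved in Section~\ref{sec:proofs}.

\subsubsection{Random walks}

The singularity conjecture of Kaimanovich--Le Prince \cite{KL} predicts that finitely supported random walks on lattices have singular hitting measures. It was recently proved for cocompact Fuchsian groups by Kosenko--Tiozzo \cite{KT} and B\'enard \cite{Ben}, and for further hyperbolic lattices by Bogachev \cite{Bog}. For hyperbolic groups which are not virtually free, Gou\"ezel--Math\'eus--Maucourant \cite{GMM} proved singularity with respect to the Patterson--Sullivan measures of word metrics. For $\CAT(-1)$ spaces the opposite holds.

\begin{corollary}\label{cor:walks}
Let $\mu$ be a symmetric probability measure on $\Gamma$ whose support is finite and generates $\Gamma$. Then there is a $\CAT(-1)$ model $Y$ whose Patterson--Sullivan measure is equivalent to the hitting measure of $\mu$. The asymptotic entropy of $\mu$ equals the product of its drift in $Y$ and the critical exponent of $Y$.
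\end{corollary}

\subsubsection{Anosov representations}

Let $\mathsf G$ be a real semisimple algebraic group and let $\theta$ be a set of simple roots invariant under the opposition involution.

\begin{corollary}\label{cor:anosov}
Let $\rho\colon\Gamma\to\mathsf G$ be $\mathsf P_\theta$-Anosov. Suppose $\varphi\in\mathfrak a_\theta^*$ is invariant under the opposition involution and positive on the non-zero vectors of the limit cone. Then there are $t>0$ and a $\CAT(-1)$ model $Y$ with $\ell_Y(\gamma)=t\,\varphi(\lambda(\rho(\gamma)))$ for all $\gamma$, where $\lambda$ is the Jordan projection.
\end{corollary}

This applies, for instance, to the Hilbert length $\log(\lambda_1/\lambda_d)$ of every Hitchin representation of a closed surface group.

\subsubsection{Gibbs measures}

\begin{corollary}\label{cor:gibbs}
On a closed negatively curved manifold, let $m$ be a flip invariant equilibrium state of a H\"older function, for example the Liouville measure. After a time change, $m$ is the measure of maximal entropy of the geodesic flow of a compact locally $\CAT(-1)$ space with the same fundamental group.
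\end{corollary}

\subsubsection{Coarse cocycles}

An expanding coarse-cocycle $\sigma$ in the sense of \cite{BCZZ} has stable lengths $\ell_\sigma(\gamma)=\lim_n\norm{\gamma^n}_\sigma/n$. It is coarsely symmetric if $\norm\gamma_\sigma-\norm{\gamma^{-1}}_\sigma$ is bounded. Examples come from all geometric actions on geodesic spaces, such as Cayley graphs.

\begin{corollary}\label{cor:dense}
For every coarsely symmetric expanding coarse-cocycle $\sigma$ on $\partial\Gamma$ and every $\epsilon>0$, there are $t>0$ and a $\CAT(-1)$ model $Y$ with
$$
(1-\epsilon)\,t\ell_\sigma\leq\ell_Y\leq(1+\epsilon)\,t\ell_\sigma.
$$
\end{corollary}

So $\CAT(-1)$ models are dense in Furman's space of metric structures on $\Gamma$ \cite{Fur}.

\subsection{Outline of the paper}

The space $Y$ will be a convex subset of $X\times\Hc$, where $\Hc$ is a Hilbert space with an orthogonal action of $\Gamma$. The metric is
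$$
e^{2u(x,q)}g_X+h,
$$
where $h$ is a hyperbolic metric of very small curvature on $\Hc$. In Section~\ref{sec:twisted} we observe that this metric is negatively curved as soon as $\Hess u\geq-\frac13g_X+\epsilon h$ for some $\epsilon>0$. This condition is preserved by suprema.

We lift each geodesic in $\Fc$ to a curve in $X\times\Hc$. Asking that the lifts be geodesics with the prescribed lengths determines the value and the first derivative of $u$ along them. We then define $u$ as a supremum of simple functions having these values and derivatives. This works provided none of these functions is too large on any other lift. In Section~\ref{sec:support} we reduce Theorem~\ref{thm:potential} to this one inequality.

Sections~\ref{sec:maps} and~\ref{sec:existence} construct lifts satisfying the inequality. They have two components. The first has small velocity and acceleration, yet produces a large gain between geodesics which come near each other in definitely different directions. This is what allows $P$ to be far from constant. The second records the whole geodesic with weights decaying at a very slow exponential rate. Between nearly equal geodesics it produces a gain which beats any H\"older error, and this is what makes the lengths exact.

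\subsection{Other approaches and related results}

Realization by Gromov hyperbolic spaces is much better understood. See Miao--Schroeder \cite{MS} and Buyalo \cite{Buy} for cross ratios, Nica--\v Spakula \cite{NS} for Green metrics, Cantrell--Mart\'inez-Granado--Reyes \cite{CMR} for time changes, and Ding--Zalloum \cite{DZ} for convergence actions. These results concern large scale geometry, whereas the $\CAT(-1)$ inequality is required at every scale.

Monod--Py \cite{MP} found new proper $\CAT(-1)$ spaces inside infinite dimensional hyperbolic space, whose length spectra are multiples of the usual ones. Xu \cite{Xu} deformed these by bending, and Duchesne--Simon \cite{DS} study the space of all actions on infinite dimensional hyperbolic space. Like these authors, we work with locally compact convex sets in an infinite dimensional manifold, but we let the curvature vary.

Several ingredients are classical. The curvature computation is a variant of that of Bishop--O'Neill for warped products \cite{BO}. The extension of $u$ follows the pattern of Whitney extension for convex functions, see \cite{AM}. The second component of our lifts is in the spirit of Assouad's snowflake embedding \cite{Ass}. The passage from cocycles to potentials is due to Ledrappier \cite{Led}.

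\part{Foundations}

\section{Cocycles and potentials}\label{sec:potentials}

For $v\in\Fc$, let $x_v\in X$ be its footpoint, $v_s$ its image under the geodesic flow at time $s$, $L_v\subset X$ the geodesic line it spans, and $v^+$ its forward endpoint. We give $\Fc$ the restriction of the Sasaki distance. The group $\Gamma$ acts cocompactly on $\Fc$. A map $f$ on $\Fc$ is \emph{$(C,\alpha)$-H\"older} if $\abs{f(v)-f(v')}\leq C\dist(v,v')^\alpha$ whenever $\dist(v,v')\leq1$, and \emph{even} if $f(-v)=f(v)$. It is \emph{smooth along orbits} if all its derivatives along the geodesic flow exist and are continuous on $\Fc$. Dots denote these derivatives.

Set
$$
\rho(v,v'):=\min\Big\{1,\ \inf_{s\in\Rb}\dist(\pm v_s,v')\Big\},
$$
where both signs are allowed. This function is continuous and vanishes exactly when $L_v=L_{v'}$. We use the exponential convergence of geodesics in the following form.

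\begin{fact}\label{fact:converge}
For every $r>0$ there is $C>0$ such that: if $n\geq1$ and the footpoints of $v'_n$ and $v'_{-n}$ are both within distance $r$ of $L_v$, then $\rho(v,v')\leq Ce^{-n}$.
\end{fact}

Fix $o\in\Cc$ and a smooth compactly supported function $\vartheta\geq0$ on $X$ with $\sum_\gamma\vartheta(\gamma^{-1}x)=1$ for $x\in\Cc$.

\begin{lemma}\label{lem:potential}
If $\sigma$ is a symmetric expanding H\"older cocycle, then there is a potential $P$ with $\int_\gamma P=\ell_\sigma(\gamma)$ for all loxodromic $\gamma$.
\end{lemma}

\begin{proof}
Let $B(x,\xi):=\sum_\gamma\vartheta(\gamma^{-1}x)\sigma(\gamma^{-1},\xi)$. Then $B(\gamma x,\gamma\xi)=B(x,\xi)-\sigma(\gamma,\xi)$ for $x\in\Cc$. So the function
$$
P_r(v):=\frac1r\Big(B(x_v,v^+)-B(x_{v_r},v^+)\Big)
$$
is $\Gamma$-invariant and $\int_\gamma P_r=\ell_\sigma(\gamma)$. It is H\"older because $v\mapsto v^+$ is locally H\"older.

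We claim that $P_r>0$ for large $r$. We may assume that $x_v$ lies in a fixed compact set, so $B(x_v,v^+)$ is bounded. If $\vartheta(\gamma^{-1}x_{v_r})\neq0$, then $\gamma^{-1}v_r$ lies in a fixed compact set and $\gamma^{-1}o$ is uniformly close to its backward ray. So $\gamma^{-1}$ stays away from $\gamma^{-1}v^+$, and
$$
-\sigma(\gamma^{-1},v^+)=\sigma(\gamma,\gamma^{-1}v^+)=\norm\gamma_\sigma+O(1).
$$
This tends to $+\infty$ with $r$, uniformly in $v$, which proves the claim. By symmetry of $\sigma$, we can take $P(v):=\frac12(P_r(v)+P_r(-v))$.
\end{proof}

\begin{lemma}\label{lem:periods}
Two expanding cocycles with the same periods are cohomologous.
\end{lemma}

\begin{proof}
Their difference $\sigma$ is bounded by \cite[Lem.\,13.3]{BCZZ}. We use the argument of Gottschalk and Hedlund. The action $\gamma(\xi,s)=(\gamma\xi,s+\sigma(\gamma,\xi))$ on $\partial\Gamma\times\Rb$ has a compact minimal set, which projects onto $\partial\Gamma$. If this set had two points in one fiber, it would be invariant under a non-zero vertical translation, which is impossible. So it is the graph of a continuous function $f$, and $\sigma(\gamma,\xi)=f(\gamma\xi)-f(\xi)$.
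\end{proof}

If $k\geq0$ is a smooth even compactly supported function of integral $1$, we call $v\mapsto\int k(s)P(v_s)\,ds$ an \emph{average} of the potential $P$. It is a potential which is smooth along orbits and takes values in $[\min P,\max P]$. It differs from $P$ by the derivative along the flow of an invariant continuous function, so it has the same periods and defines a conjugate time change. By spreading $k$ out, we can make its first two derivatives as small as we like.

Given a potential $P$ which is smooth along orbits, let $\psi^\tau$ be the geodesic flow run at speed $1/P$, and let
$$
Df:=\dot f/P
$$
denote differentiation along $\psi^\tau$. Note that $\psi^\tau(-v)=-\psi^{-\tau}(v)$.

Finally, set $\varrho(x,y):=\sqrt{1+\dist(x,y)^2}-1$. This is smooth in $x$, with gradient of norm at most $1$, and Hessian comparison gives
\begin{equation}\label{eq:varrho}
0\leq\Hess_x\varrho\leq(1+b)g_X.
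\end{equation}

\section{Twisted products}\label{sec:twisted}

Let $(Q,h)$ be a finite dimensional Riemannian manifold and let $u$ be a smooth function on $X\times Q$. Consider the metric
$$
g_u:=e^{2u}g_X+h.
$$
We write tangent vectors as $V=a+m$ with $a\in TX$ and $m\in TQ$, and $\abs a$ always denotes the $g_X$-norm. We write $\Hess u$ for the Hessian in the product metric $g_X+h$.

On vector fields lifted from the factors, the Levi-Civita connection of $g_u$ is
\begin{gather*}
\nabla_mm'=\nabla^Q_mm',\qquad \nabla_ma=\nabla_am=(mu)a,\\
\nabla_aa'=\nabla^X_aa'+(au)a'+(a'u)a-g_u(a,a')\operatorname{grad}_{g_u}u.
\end{gather*}
Consequently, for functions $\varphi$ on $Q$ and $F$ on $X$,
\begin{align}
\Hess_{g_u}\varphi(V,V)&=\Hess_h\varphi(m,m)+e^{2u}\abs a^2h^{-1}(d_qu,d\varphi),\label{eq:hessQ}\\
\Hess_{g_u}F(V,V)&=\Hess_XF(a,a)-2\,du(V)\,dF(a)+\abs a^2g_X(\nabla_xu,\nabla F).\label{eq:hessX}
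\end{align}

\begin{lemma}\label{lem:curvature}
Suppose that $h$ has curvature $-\kappa^2$, that $u\leq u_{\max}$, and that $\Hess u\geq-\frac13g_X+\epsilon h$. Then the sectional curvature of $g_u$ is at most $-\min\{\frac13e^{-2u_{\max}},\epsilon,\kappa^2\}$.
\end{lemma}

\begin{proof}
The formulas for $\nabla$ give
\begin{gather*}
R(m,m')a=0,\qquad R(m,m')m''=R^Q(m,m')m'',\\
R(a,m)m'=-\big(\Hess u(m,m')+(mu)(m'u)\big)a,\\
R(a,a')m=\Hess u(a,m)\,a'-\Hess u(a',m)\,a.
\end{gather*}
The slices $X\times\{q\}$ are totally umbilic and conformal to $X$. So, if $a_1\perp a_2$, the Gauss equation and the formula for a conformal change yield
$$
-g_u(R(a_1,a_2)a_2,a_1)\geq e^{2u}\Big(\abs{a_1}^2\abs{a_2}^2+\abs{a_2}^2\Hess u(a_1,a_1)+\abs{a_1}^2\Hess u(a_2,a_2)\Big).
$$
Here we used that $X$ has curvature at most $-1$, and dropped the terms quadratic in $du$, whose sum is non-negative.

Every tangent plane has a basis $V_i=a_i+m_i$, $i=1,2$, with $a_1\perp a_2$. Expanding, we find that $-g_u(R(V_1,V_2)V_2,V_1)$ is at least
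\begin{align*}
&e^{2u}\Big(\abs{a_1}^2\abs{a_2}^2+\abs{a_2}^2\Hess u(V_1,V_1)+\abs{a_1}^2\Hess u(V_2,V_2)\Big)+\kappa^2\abs{m_1\wedge m_2}_h^2\\
&\quad\geq\tfrac13e^{2u}\abs{a_1}^2\abs{a_2}^2+\epsilon e^{2u}\big(\abs{a_2}^2\abs{m_1}_h^2+\abs{a_1}^2\abs{m_2}_h^2\big)+\kappa^2\abs{m_1\wedge m_2}_h^2.
\end{align*}
The lemma follows by comparing this with
\[
\abs{V_1\wedge V_2}_{g_u}^2=e^{4u}\abs{a_1}^2\abs{a_2}^2+e^{2u}\big(\abs{a_2}^2\abs{m_1}_h^2+\abs{a_1}^2\abs{m_2}_h^2\big)+\abs{m_1\wedge m_2}_h^2.\qedhere
\]
\end{proof}

From now on $Q$ is a real Hilbert space $\Hc$, or a subspace of it, with the metric
$$
h=\abs{dq}^2-\frac{\kappa^2\ip{q,dq}^2}{1+\kappa^2\abs q^2}.
$$
This is the hyperboloid model of curvature $-\kappa^2$, viewed as a graph over $\Hc$. It is invariant under the orthogonal group, and on bounded sets it is uniformly equivalent to the flat metric. The covariant acceleration of a curve is $q''-\kappa^2h(q',q')q$. Identifying covectors with vectors by $\ip{\cdot,\cdot}$, we have
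\begin{equation}\label{eq:hyperboloid}
\Hess_h\varphi=d^2\varphi+\kappa^2\ip{d\varphi,q}h,\qquad h^{-1}(e,e')=\ip{e,e'}+\kappa^2\ip{e,q}\ip{e',q}.
\end{equation}

\section{Support systems}\label{sec:support}

\begin{definition}\label{def:support}
Let $P$ be a potential which is smooth along orbits. A \emph{support system} for $P$ consists of
\begin{itemize}
\item a separable real Hilbert space $\Hc$ with an orthogonal action of $\Gamma$, and constants $\epsilon,\kappa,c>0$;
\item continuous equivariant maps $v\mapsto q_v$ and $v\mapsto\bar p_v$ from $\Fc$ to $\Hc$;
\item smooth functions $\omega_v$ on $X$ such that $(v,x)\mapsto\omega_v(x)$ is continuous and $\Gamma$-invariant.
\end{itemize}
Writing
$$
u_v(x,q):=\frac\epsilon2\abs q^2+\ip{\bar p_v,q}+\omega_v(x)\quad\text{and}\quad U(v):=u_v(x_v,q_v),
$$
we require the following.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\abs{\bar p_v}\leq\epsilon/\kappa$.
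\item\label{S2} $\Hess\omega_v\geq-\frac13g_X$. The gradient and Hessian of $\omega_v$, and the quantity $\omega_v(x)+c\dist(x,x_v)$, are bounded uniformly in $v$ and $x$.
\item\label{S3} The maps $q$ and $U$ are smooth along orbits and, with $E:=e^{2U}/P^2$,
$$
E+h(Dq,Dq)=1,\qquad h(\nabla^h_DDq,\cdot)=E\,d_qu_v,\qquad D(e^{2U}/P)\,v=E\,\nabla_xu_v,
$$
where the derivatives of $u_v$ are taken at $(x_v,q_v)$.
\item\label{S4} $u_v(x_{v'},q_{v'})\leq U(v')$ for all $v,v'\in\Fc$.
\end{enumerate}
\end{definition}

By cocompactness $q_v$ and $U(v)$ are bounded. Consider the curves
$$
c_v(\tau):=(x_{\psi^\tau v},q_{\psi^\tau v}).
$$
Condition~\ref{S3} says that $c_v$ has unit speed for the time dependent metric $g_{u_{\psi^\tau v}}$ and solves the Euler--Lagrange equations of the corresponding energy.

\begin{proposition}\label{prop:support}
If $P$ has a support system, then Theorem~\ref{thm:potential} holds for $P$.
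\end{proposition}

The proof occupies the remainder of this section. Fix $R_1>\max\{1/\kappa,\sup_v\abs{q_v}\}$ and let $\Bb\subset\Hc$ be the closed ball of radius $R_1$. Let $u_0(x,q):=\frac\epsilon2\abs q^2-C_0$, where $C_0$ is so large that $u_0(x_v,q_v)\leq U(v)$ for all $v$. Define
$$
u:=\max\Big\{u_0,\ \sup_{v\in\Fc}u_v\Big\}.
$$
By~\ref{S2}, there is $R_2$ such that
\begin{equation}\label{eq:inactive}
u_v(x,q)<u_0(x,q)-2\quad\text{whenever }\dist(x,x_v)\geq R_2\text{ and }\abs q\leq R_1+1.
\end{equation}
The function $u$ is $\Gamma$-invariant, bounded and Lipschitz on $Z:=X\times\Bb$. We give $Z$ the distance $\dist_Z$ obtained by minimizing the $g_u$-length of Lipschitz paths. It is bi-Lipschitz to the product distance. So $Z$ is a complete length space on which $\Gamma$ acts by isometries.

\begin{lemma}\label{lem:CAT}
$Z$ is $\CAT(-t^2)$ for some $t>0$.
\end{lemma}

\begin{proof}
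Choose a dense sequence $(v^i)$ in $\Fc$ and increasing finite dimensional subspaces $\Hc_n\subset\Hc$ with dense union. Let $M_n$ be the convolution of $\max\colon\Rb^{n+1}\to\Rb$ with a smooth probability density supported in $[-\frac1n,\frac1n]^{n+1}$. Then $M_n$ is smooth, convex and within $\frac1n$ of the maximum. Its partial derivatives are non-negative, sum to $1$, and vanish for each coordinate which is more than $2$ below the maximum. Set
$$
u^n:=M_n(u_0,u_{v^1},\dots,u_{v^n}).
$$
Then $u^n\to u$ uniformly on bounded subsets of $Z$. On $\{\abs q\leq R_1+1\}$, the functions $u^n$ and their gradients are bounded uniformly in $n$, and
\begin{equation}\label{eq:gradient}
d_qu^n=\epsilon q+\bar p,\quad\text{with }\bar p\text{ in the convex hull of }\{0\}\cup\{\bar p_v:\dist(x,x_v)\leq R_2\}.
\end{equation}
So~\ref{S1} gives
\begin{equation}\label{eq:radial}
\kappa^2\ip{d_qu^n,q}\geq\epsilon\big(\kappa^2\abs q^2-\kappa\abs q\big)\geq-\epsilon/4.
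\end{equation}
The same bound holds for $u_0$ and for each $u_v$. By~\eqref{eq:hyperboloid} and~\ref{S2}, these functions have Hessian at least $-\frac13g_X+\frac{3\epsilon}4h$ on $X\times\Hc_n$, and hence so does $u^n$. By Lemma~\ref{lem:curvature}, the metric $g_{u^n}$ on $X\times\{q\in\Hc_n:\abs q<R_1+1\}$ has curvature at most $-t^2$, for some $t>0$ independent of $n$.

By~\eqref{eq:hessQ}, \eqref{eq:hyperboloid} and~\eqref{eq:radial}, the function $\abs q^2$ is $g_{u^n}$-convex where $\abs q>1/\kappa$. So $Z_n:=X\times(\Bb\cap\Hc_n)$ is locally convex in this manifold. It is complete and simply connected, so its length metric $\dist_n$ is $\CAT(-t^2)$ by the Cartan--Hadamard theorem \cite[II.4.1]{BH}, and its geodesics are Riemannian geodesics.

A path in $Z_n$ is a path in $Z$, so $\dist_Z\leq(1+o(1))\dist_n$ on bounded sets. Conversely, the $g_{u^n}$-lengths of the orthogonal projections to $Z_n$ of a Lipschitz path converge to its $g_u$-length. Thus $\dist_n\to\dist_Z$ on the dense set $\bigcup_nZ_n$. A complete length space which is a four-point limit of $\CAT(-t^2)$ spaces is $\CAT(-t^2)$ \cite[II.3.9]{BH}.
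\end{proof}

\begin{lemma}\label{lem:geodesic}
Each $c_v$ is a unit speed geodesic line in $Z$.
\end{lemma}

\begin{proof}
Write $G_\tau:=g_{u_{\psi^\tau v}}$. Then $g_u\geq G_\tau$ everywhere, and~\ref{S4} gives equality at $c_v(\tau)$. In particular $c_v$ has unit speed. Let $I$ be a short interval and work in a normal chart of $X$. Consider a nearby Lipschitz path $c_v+y$ in $Z$, with $y=0$ on $\partial I$. Taylor expansion gives constants $C,C'>0$ with
$$
G_\tau\big|_{c_v+y}(c_v'+y',c_v'+y')\geq1+\Lambda_\tau(y,y')+C'\abs{y'}^2-C\big(\abs y\abs{y'}+\abs y^2\big),
$$
where $\Lambda_\tau$ is the linear term. By~\ref{S3}, $\int_I\Lambda_\tau(y,y')\,d\tau=0$. By the Poincar\'e inequality, the quadratic terms have non-negative integral when $I$ is short. So $c_v|_I$ minimizes the $g_u$-energy among nearby paths. A shorter path with the same endpoints, parametrized at constant speed, would be nearby and have smaller energy. Hence $c_v$ is a local geodesic, and therefore a geodesic by Lemma~\ref{lem:CAT}.
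\end{proof}

Let $Y\subset Z$ be the closed convex hull of the union of the lines $c_v$. It is $\Gamma$-invariant.

\begin{lemma}\label{lem:proper}
$Y$ is proper, and $\Gamma$ acts on it properly and cocompactly.
\end{lemma}

\begin{proof}
Midpoints in $Z_n$ are approximate midpoints in $Z$, so they converge to midpoints in $Z$. Hence a closed set $Z'\subset Z$ is convex if, for all large $n$, it is preserved by the orthogonal projection to $Z_n$ and $Z'\cap Z_n$ is convex in $Z_n$. We apply this twice.

First let $Z':=\{\dist(x,\Cc)\leq R_2\}$. Outside $Z'$ the function $u^n$ is independent of $x$, by~\eqref{eq:inactive}. There, geodesics of $Z_n$ project to monotonically reparametrized geodesics of $X$, or to points. Since the $R_2$-neighborhood of $\Cc$ is convex in $X$, a geodesic cannot leave $Z'$ and return to it. So $Z'$ is convex and $Y\subset Z'$. It follows that the action on $Y$ is cobounded. It is proper because the action on $X$ is.

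It remains to show that bounded subsets of $Y$ are totally bounded. For $\theta>0$ and $0<\lambda\leq1$, let $F(x):=\theta e^{\lambda\varrho(x,o)}$. By~\eqref{eq:varrho} and~\eqref{eq:hessX}, we have $\Hess_{g_{u^n}}F\leq C\lambda F\,g_{u^n}$, with $C$ independent of $n,\theta,\lambda$. Fix $\lambda$ with $C\lambda<\min\{\kappa^2,\epsilon/2\}$.

Given $\theta$, there is $j$ such that for every unit vector $e\perp\Hc_j$ and every $v\in\Fc$,
$$
\abs{\ip{q_v,e}}\leq F(x_v)\qquad\text{and}\qquad\abs{\ip{\bar p_v,e}}\leq\frac\epsilon4e^{-\lambda R_2}F(x_v).
$$
Indeed, these inequalities hold automatically for $v$ outside a compact set, and on a compact set $q_v$ and $\bar p_v$ have compact range. Suppose also that $e\in\Hc_n$, and let $\varphi(q):=\ip{q,e}$. At a point of $Z_n$ where $\varphi>F$, equations~\eqref{eq:hessQ}, \eqref{eq:hyperboloid}, \eqref{eq:gradient} and~\eqref{eq:radial} give
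$$
\Hess_{g_{u^n}}\varphi(V,V)\geq\kappa^2\varphi\,h(m,m)+e^{2u^n}\abs a^2\Big(\epsilon\varphi-\frac\epsilon4F-\frac\epsilon4\varphi\Big)>\Hess_{g_{u^n}}F(V,V)
$$
for all $V\neq0$. So $\varphi-F$ has no positive interior maximum along a geodesic of $Z_n$. Therefore $\{\varphi\leq F\}$ is convex in $Z$, and it contains $Y$.

The vectors $e$ we have allowed are dense in the unit sphere of $\Hc_j^\perp$. Hence every $(x,q)\in Y$ satisfies $\dist(q,\Hc_j)\leq\theta e^{\lambda\varrho(x,o)}$. Since $\theta$ is arbitrary and $\Hc_j$ is finite dimensional, bounded subsets of $Y$ are totally bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:support}]
If $v$ is tangent to the axis of $\gamma$, then $\gamma$ translates the line $c_v$ by $\int_\gamma P$. So this is the translation length of $\gamma$ in $Y$. The projection $Y\to X$ is an equivariant quasi-isometric embedding, and distinct points of $\partial Y=\partial\Gamma$ are joined by a unique line. So $v\mapsto c_v$ is a continuous equivariant bijection onto the space of parametrized geodesic lines of $Y$, and it carries $\psi^\tau$ to the geodesic flow. It is a homeomorphism because both actions are proper and cocompact. Multiplying distances by $t$ makes $Y$ a $\CAT(-1)$ model.
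\end{proof}

\part{Constructing support systems}

\section{Two equivariant maps into Hilbert space}\label{sec:maps}

In this section $P$ is a potential which is smooth along orbits, with $1\leq P\leq M$. By~\ref{S3}, the derivative $d_qu_v$ is essentially a positive multiple of the acceleration $D^2q_v$. So to obtain~\ref{S4} we want $\ip{D^2q_v,q_v-q_{v'}}$ to be large.

\subsection{Separating distinct geodesics}

\begin{lemma}\label{lem:z}
Given $R,M_0,\eta,\delta>0$, there are a countable $\Gamma$-set $J$ and an even equivariant map $z\colon\Fc\to\ell^2(J)$, smooth along orbits, with $z$ and $Dz$ H\"older, such that, with
$$
\Phi_z(v,v'):=\ip{D^2z_v,z_v-z_{v'}},
$$
\begin{enumerate}
\item $\abs{D^iz}\leq\delta$ for $i=1,2,3$;
\item $\Phi_z\geq-\delta$ everywhere;
\item $\Phi_z(v,v')\geq M_0$ if $\dist(x_v,x_{v'})\leq R$ and $\rho(v,v')\geq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
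We may assume $\delta\leq1$. For functions $k$ on $\Rb$ and $f$ on $T^1X$, write
$$
(k*f)(v):=\int k(\tau)f(\psi^\tau v)\,d\tau.
$$
If $L_v\neq L_{v'}$, there are even smooth bump functions $f$ and $f'$, positive at $v$ and $v'$ respectively, such that no orbit of the geodesic flow meets both $\supp f$ and $\supp f'$. The set of pairs in (3) is compact modulo $\Gamma$. Taking finitely many such pairs of functions and all their translates, we obtain an equivariant family $(f_j,f'_j)_{j\in J}$, with $J$ a finite union of copies of $\Gamma$, such that
$$
\Omega(v,v'):=\sum_{j\in J}f_j(v)\,(1*f'_j)(v')
$$
is positive on the pairs in (3). After rescaling the $f_j$, it is at least $M_0+1$ there.

We claim that there is $C_1$ such that
\begin{equation}\label{eq:Omega}
\int\Omega(\psi^\tau v,v')\,d\tau\leq C_1\quad\text{for all }v,v'\in\Fc.
\end{equation}
The function $\Omega$ is bounded. By compactness of the supports, there are $r,\eta'>0$ such that $\Omega(v,v')\neq0$ implies $\dist(x_v,L_{v'})\leq r$ and $\rho(v',v)\geq\eta'$. Along the orbit of $v$, the first condition holds on an interval. By Fact~\ref{fact:converge}, the second can then hold only within bounded distance of the ends of that interval. This proves~\eqref{eq:Omega}.

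Choose a smooth even compactly supported function $k$ with $\int k=1$ and $0\leq k\leq\delta/(2C_1)$. The function $K(\tau):=\int_{\abs\tau}^\infty(s-\abs\tau)k(s)\,ds$ is even and compactly supported, and $K''$ is $k$ minus the Dirac mass at $0$. So
$$
B_v:=\big((K*f_j)(v)\big)_{j\in J}\quad\text{satisfies}\quad D^2B_v=\big((k*f_j)(v)-f_j(v)\big)_{j\in J}.
$$
Let $\chi\colon\Rb\to[0,1]$ be smooth, even, compactly supported and equal to $1$ near $0$. For large $N$, set
$$
S_v:=\big((\chi(\cdot/N)*f'_j)(v)\big)_{j\in J}\qquad\text{and}\qquad z:=N^{1/4}S+N^{-1/4}B.
$$
This map is even, equivariant and smooth along orbits. Both $z$ and $Dz$ are H\"older, since $\psi^\tau$ is H\"older uniformly for bounded $\tau$.

For $i\leq3$, the vector $D^iS_v$ has $O(N)$ non-zero coordinates, each of size $O(N^{-i})$. So $\abs{D^iS}=O(N^{1/2-i})$, while $\abs{D^iB}=O(1)$. Thus $\abs{D^iz}=O(N^{-1/4})$ for $i=1,2,3$, which gives (1).

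Since no orbit meets both $\supp f_j$ and $\supp f'_j$, we have $\ip{D^2B_v,S_v}=0$. The bounds above therefore give
\begin{align*}
\Phi_z(v,v')&=-\ip{D^2B_v,S_{v'}}+O(N^{-1/2})\\
&=\sum_jf_j(v)(S_{v'})_j-\sum_j(k*f_j)(v)(S_{v'})_j+O(N^{-1/2}).
\end{align*}
Now $0\leq(S_{v'})_j\leq(1*f'_j)(v')$, so by~\eqref{eq:Omega} the second sum is at most $\delta/2$. The first sum is non-negative, and for large $N$ it equals $\Omega(v,v')$ whenever $\dist(x_v,x_{v'})\leq R$. This gives (2) and (3).
\end{proof}

\subsection{Separating nearby geodesics}

\begin{lemma}\label{lem:w}
Given $R>0$, there are $C,\alpha>0$ with the following property. For every $T\geq1$ there is an even equivariant map $w\colon\Fc\to L^2(X)$, smooth along orbits, such that, with
$$
\Phi_w(v,v'):=\ip{D^2w_v,w_v-w_{v'}}-\frac1{2T^2}\abs{w_v-w_{v'}}^2,
$$
\begin{enumerate}
\item $\abs w$ and $\abs{Dw}$ are constant, and $\abs{Dw}^2\leq\frac12$;
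\item $\Phi_w\geq-2$ everywhere;
\item $\Phi_w(v,\cdot)$ is $(C,\alpha)$-H\"older on $\{v':\dist(x_v,x_{v'})\leq R+1\}$;
\item $s\mapsto\Phi_w(v,v_s)$ has $C^2$-norm at most $C/T$ on $[-R-1,R+1]$;
\item if $\dist(x_v,x_{v'})\leq R$, then $\abs{w_v-w_{v'}}^2\geq\frac{T^2}4\big(\rho(v,v')/2\big)^{C/T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in X$, let $\tau_v(y)$ be the time $\tau$ at which $x_{\psi^\tau v}$ is the point of $L_v$ nearest to $y$. Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$, supported in $[0,1)$ and equal to $1$ near $0$. The push-forward of $\chi(\dist(y,L_v))^2\,dy$ under the nearest point projection to $L_v$ has the form $\mathcal V(v_s)\,ds$, where $\mathcal V$ is a smooth, positive, even, invariant function on $T^1X$. Set
$$
\phi_v(y):=\chi(\dist(y,L_v))\,\sqrt{(P/\mathcal V)(\psi^{\tau_v(y)}v)}.
$$
The function $\phi_v$ depends only on the line $L_v$. Since $d\tau=P\,ds$, we have
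\begin{equation}\label{eq:normalized}
\int_Xf(\tau_v(y))\,\phi_v(y)^2\,dy=\int_\Rb f(\tau)\,d\tau
\end{equation}
for all integrable $f$.

Let $\mathsf a$ be a smooth even convex function with $\mathsf a(\tau)=\abs\tau$ for $\abs\tau\geq1$. Define
$$
w_v(y):=\sqrt{T/2}\;e^{-\mathsf a(\tau_v(y))/T}\,\phi_v(y).
$$
This map is even and equivariant. Since $D\tau_v(y)=-1$ and the tails decay exponentially, it is smooth along orbits. Part (1) follows from~\eqref{eq:normalized}, using $\abs{\mathsf a'}\leq1$ and $\mathsf a(\tau)\geq\abs\tau$.

Because $\abs w$ is constant, $\Phi_w(v,v')=\ip{T^{-2}w_v-D^2w_v,\,w_{v'}-w_v}$. Explicitly,
\begin{equation}\label{eq:Phiw}\Phi_w(v,v')=\frac12\int_X\mathsf b(\tau_v)\,\phi_v\,\Big(e^{-\mathsf a(\tau_{v'})/T}\phi_{v'}-e^{-\mathsf a(\tau_v)/T}\phi_v\Big)\,dy,
\end{equation}
where $\mathsf b:=\big(\mathsf a''+(1-\mathsf a'^2)/T\big)e^{-\mathsf a/T}$. The function $\mathsf b$ is non-negative, supported in $[-1,1]$ and bounded independently of $T$, and $\int\mathsf b\leq4$. Dropping the first term in~\eqref{eq:Phiw} and using~\eqref{eq:normalized} gives (2).

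The integrand in~\eqref{eq:Phiw} is supported within bounded distance of $x_v$. There, $\tau_{v'}(y)$ and $\phi_{v'}(y)$ are uniformly H\"older in $v'$ as long as $\dist(x_v,x_{v'})\leq R+1$. This gives (3). For (4), note that $\phi_{v_s}=\phi_v$, that $\tau_{v_s}=\tau_v-\int_0^sP(v_r)\,dr$, and that the first two derivatives of $e^{-\mathsf a/T}$ are $O(1/T)$.

For (5) we may assume $\rho:=\rho(v,v')>0$. By Fact~\ref{fact:converge}, there is $C'=C'(R)\geq2$ such that, with $n:=C'\log(2/\rho)$, one of the footpoints of $v'_{\pm n}$ has distance more than $R+3$ from $L_v$. Replacing $v'$ by $-v'$ if necessary, we can assume it is that of $v'_n$. By convexity of the distance to $L_v$, the same holds for all $v'_s$ with $s\geq n$. So $w_v$ vanishes on $\supp\phi_{v'}\cap\{\tau_{v'}\geq Mn\}$. By~\eqref{eq:normalized},
\[
\abs{w_v-w_{v'}}^2\geq\frac T2\int_{Mn}^\infty e^{-2\tau/T}\,d\tau=\frac{T^2}4(\rho/2)^{2MC'/T}.\qedhere
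\]
\end{proof}

\section{Existence of support systems}\label{sec:existence}

Theorem~\ref{thm:potential} is unaffected by rescaling or averaging the potential. So it follows from Proposition~\ref{prop:support} and the next result.

\begin{proposition}\label{prop:existence}
If $P$ is a potential with $1\leq P\leq M$, then some average of $P$ has a support system.
\end{proposition}

\subsection{Choosing the constants}

Let $c:=1/(6+6b)$ and $M_0:=\log M+8$, and define $R$ by
$$
c\big(\sqrt{1+R^2}-1\big)=M_0.
$$
In this section, the constants implied by $O(\cdot)$ depend only on $X$, $\Gamma$ and $M$. We make the following choices, in order.
\begin{enumerate}
\item Fix a small $\delta>0$, depending only on $X$, $\Gamma$ and $M$.
\item Replace $P$ by an average with $|\dot P|,|\ddot P|\leq\delta$.
\item Let $C,\alpha$ be given by Lemma~\ref{lem:w}. Choose $0<\eta<1$ so that $C\eta^\alpha\leq\delta$ and $\log P$ varies by at most $\delta$ over distances at most $\eta$.
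\item Let $z$ be given by Lemma~\ref{lem:z} for $R,M_0,\eta,\delta$.
\item Take $T$ large, let $w$ be given by Lemma~\ref{lem:w}, and put $\epsilon:=1/(2T^2)$.
\item Take $\kappa>0$ small, depending on all previous choices.
\end{enumerate}

\subsection{The supporting functions}

Let $\Hc:=L^2(X)\oplus\ell^2(J)$ and $q_v:=(w_v,z_v)$. Since $\abs w$ is constant,
$$
\Kc:=h(Dq,Dq)=\abs{Dw}^2+\abs{Dz}^2-\frac{\kappa^2\ip{z,Dz}^2}{1+\kappa^2\abs w^2+\kappa^2\abs z^2}.
$$
The first term is a constant which is at most $\frac12$. The last term tends to $0$ with $\kappa$, in a H\"older norm and together with its first two derivatives along orbits. So $A:=1/(1-\Kc)$ satisfies $1\leq A\leq3$. The oscillation of $\log A$ and its first two derivatives along orbits are $O(\delta)$, and $\log A$ is H\"older with constants independent of $T$.

Define
\begin{gather*}
U:=\log P-\tfrac12\log A,\qquad\zeta:=\frac{\dot P}P-\frac{\dot A}A,\\
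H:=\frac{\Kc+\ip{q,D^2q}}{1+\kappa^2\abs q^2},\qquad p:=A\,(D^2q-\kappa^2Hq).
\end{gather*}
Then $\zeta=O(\delta)$. From $\nabla^h_DDq=D^2q-\kappa^2\Kc q$ we get
\begin{equation}\label{eq:p}
\ip{p,\cdot}=A\,h(\nabla_D^hDq,\cdot).
\end{equation}
In particular $\ip{p,\dot q}=A\dot\Kc/2=\dot A/(2A)$, and so
\begin{equation}\label{eq:chain}
\dot U=\zeta+\ip{p,\dot q}.
\end{equation}

Let $l_v(x):=\chi(\dist(x,x_v))\,g_X(\exp_{x_v}^{-1}x,v)$, with $\chi$ as in the proof of Lemma~\ref{lem:w}. These functions have uniformly bounded $C^2$-norms, $l_v(x_v)=0$ and $\nabla l_v(x_v)=v$. Set
$$
u_v(x,q):=U(v)+\ip{p_v,q-q_v}+\frac\epsilon2\abs{q-q_v}^2+\zeta(v)l_v(x)-c\varrho(x,x_v).
$$
This has the form required by Definition~\ref{def:support}, with $\bar p_v=p_v-\epsilon q_v$.

Condition~\ref{S1} holds because $\bar p_v$ stays bounded as $\kappa\to0$. Condition~\ref{S2} follows from~\eqref{eq:varrho} and $\zeta=O(\delta)$. For~\ref{S3}, note that $E=1/A=1-\Kc$, which is the first equation. The second is~\eqref{eq:p}, and the third is $D(P/A)=\zeta/A$.

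\subsection{The main inequality}

It remains to prove~\ref{S4}. Using once more that $\abs w$ is constant, we compute
\begin{equation}\label{eq:split}
U(v')-u_v(x_{v'},q_{v'})=\frac12\Big(A(v)\big(T^{-2}-\kappa^2H(v)\big)-\epsilon\Big)\abs{w_v-w_{v'}}^2+W(v,v'),
\end{equation}
where
\begin{align*}
W(v,v')&:=\log\frac{P(v')}{P(v)}+c\varrho(x_{v'},x_v)+A(v)\big(\Phi_w+\Phi_z\big)(v,v')+\Ec(v,v'),\\
\Ec(v,v')&:=\frac12\log\frac{A(v)}{A(v')}-\zeta(v)l_v(x_{v'})-\kappa^2A(v)H(v)\ip{z_v,z_v-z_{v'}}-\frac\epsilon2\abs{z_v-z_{v'}}^2.
\end{align*}
For small $\kappa$, the coefficient of $\abs{w_v-w_{v'}}^2$ in~\eqref{eq:split} is at least $1/(8T^2)$.

Since $z$ was fixed before $T$ and $\kappa$, the function $\Ec$ and its first two derivatives along the orbit of $v'$ are $O(\delta)$. For the same reason, and by Lemma~\ref{lem:w}(3), the function $W(v,\cdot)$ is $(C_1,\alpha_1)$-H\"older on $\{v':\dist(x_v,x_{v'})\leq R+1\}$, with $C_1$ and $\alpha_1$ \emph{independent of $T$}. It is also even.

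\begin{lemma}\label{lem:far}
If $\dist(x_v,x_{v'})\geq R$ or $\rho(v,v')\geq\eta$, then $W(v,v')\geq0$.
\end{lemma}

\begin{proof}
Either $c\varrho(x_{v'},x_v)\geq M_0$, or $\Phi_z(v,v')\geq M_0$ by Lemma~\ref{lem:z}(3). We always have $\varrho\geq0$, $\Phi_z\geq-\delta$, $\Phi_w\geq-2$ and $1\leq A\leq3$. So in both cases $W\geq-\log M+M_0-6-O(\delta)\geq0$.
\end{proof}

\begin{lemma}\label{lem:same}
If $\abs s\leq R+1$, then $W(v,v_s)\geq0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:chain} and~\eqref{eq:split}, the function $s\mapsto W(v,v_s)$ and its first derivative vanish at $s=0$. The term $c\varrho$ has second derivative $c(1+s^2)^{-3/2}$. Every other term has second derivative $O(\delta)$, by the choice of $P$, Lemma~\ref{lem:z}(1) and Lemma~\ref{lem:w}(4). So for small $\delta$ the function is convex on $[-R-1,R+1]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
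By Lemma~\ref{lem:far}, we only need to check~\ref{S4} when $\dist(x_v,x_{v'})<R$ and $\rho:=\rho(v,v')<\eta$. Replacing $v'$ by $-v'$ if necessary, there is $s$ with $\abs s\leq R+1$ and $\dist(v_s,v')=\rho$.

We bound $W(v,v')$ from below in two ways. First, Lemma~\ref{lem:same} and H\"older continuity give $W(v,v')\geq-C_1\rho^{\alpha_1}$. Second, the choices of $P$ and $\eta$, together with Lemma~\ref{lem:w}(3) and (4), show that $\log(P(v')/P(v))$ and $\Phi_w(v,v')$ are $O(\delta)$. Since $\Phi_z\geq-\delta$ and $\varrho\geq0$, we get $W(v,v')\geq-O(\delta)\geq-\frac1{100}$.

Combining these bounds with~\eqref{eq:split} and Lemma~\ref{lem:w}(5), we obtain
$$
U(v')-u_v(x_{v'},q_{v'})\geq\frac1{32}(\rho/2)^{C/T}-\min\Big\{\frac1{100},\,C_1\rho^{\alpha_1}\Big\}.
$$
Put $r:=C/(\alpha_1T)$, which lies in $(0,1)$ for large $T$. The minimum is at most $100^{r-1}C_1^r\rho^{C/T}$. As $T\to\infty$, we have $100^{r-1}C_1^r\to\frac1{100}$ and $\frac1{32}2^{-C/T}\to\frac1{32}$. So for large $T$ the right hand side is non-negative for every $\rho$, which proves~\ref{S4}.
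\end{proof}

\part{Applications}

\section{Proofs of the main theorem and its corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
$(2)\Rightarrow(1)$: The Busemann cocycle of a $\CAT(-1)$ model is symmetric, and it is expanding with $\norm\gamma=\dist(o,\gamma o)$. It is H\"older for the visual metric of $Y$, which is H\"older equivalent to that of $X$ \cite{Bou}. Symmetry and expansion are invariant under cohomology.

$(1)\Rightarrow(2)$: We may assume that $\sigma$ is H\"older. By Lemma~\ref{lem:potential} and Theorem~\ref{thm:potential}, there are $t>0$ and a $\CAT(-1)$ model $Y$ with $\ell_Y=t\ell_\sigma$. By Lemma~\ref{lem:periods}, there is a continuous function $f$ with
$$
t\sigma(\gamma,\xi)=\beta_Y(\gamma,\xi)+f(\gamma\xi)-f(\xi).
$$
Finally, if $d\gamma_*\nu/d\nu=e^{-\delta\sigma(\gamma^{-1},\cdot)}$ for all $\gamma$, then $e^{\delta f/t}\nu$ satisfies the same relation for $\beta_Y$, with exponent $\delta/t$.
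\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walks}]
Let $\nu$ be the hitting measure and let
$$
\sigma(\gamma,\xi):=-\log\frac{d\gamma^{-1}_*\nu}{d\nu}(\xi),
$$
where the derivative is represented by the Martin kernel. This cocycle is H\"older \cite{INO}. It is expanding, with $\norm\gamma_\sigma$ the Green distance from the identity to $\gamma$ \cite[\S1.2.5]{BCZZ}, and it is symmetric because $\mu$ is. By definition, $\nu$ is a Patterson--Sullivan measure for $\sigma$ of dimension $1$. So Theorem~\ref{thm:main} gives the first assertion, and $Y$ has critical exponent $1/t$.

Since $\dist(o,\gamma o)=t\norm\gamma_\sigma+O(1)$, the drift in $Y$ is $t$ times the drift in the Green metric. The latter equals the asymptotic entropy \cite{BHM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anosov}]
Apply $\varphi$ to the partial Iwasawa cocycle and pull back by the limit map of $\rho$. The resulting cocycle has periods $\varphi(\lambda(\rho(\gamma)))$, so it is symmetric. It is expanding by \cite[\S11]{BCZZ2} and \cite[Prop.\,3.4]{BCZZ}. It is H\"older because the limit map is \cite[Thm.\,6.1]{BCLS}. So Theorem~\ref{thm:main} applies.
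\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}]
Since $m$ is flip invariant, it is the equilibrium state of an even H\"older function $F$, which we normalize to have pressure $0$. For every invariant probability measure $m'$, the entropy of $m'$ is at most $-\int F\,dm'$, with equality only for $m'=m$. As $m$ has positive entropy, $-\int F\,dm'>0$ for all $m'$. So a long symmetric time average $P$ of $-F$ is a potential. By Abramov's formula, the time change of $m$ is the unique measure of maximal entropy for the flow run at speed $1/P$. Now apply Theorem~\ref{thm:potential}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
By \cite[Thms.\,1.11 and 1.13]{BCZZ}, there is a $\Gamma$-invariant coarsely additive potential $\Psi$ on $\Cc$ with $\Psi(o,\gamma o)=\norm\gamma_\sigma+O(1)$. In particular, $\Psi$ is additive along geodesics up to bounded error, and $\Psi(x,y)\to\infty$ as $\dist(x,y)\to\infty$. For $r>0$, set
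$$
P_r(v):=\frac1{4r}\sum_{\gamma_1,\gamma_2\in\Gamma}\vartheta(\gamma_1^{-1}x_{v_{-r}})\,\vartheta(\gamma_2^{-1}x_{v_r})\Big(\norm{\gamma_1^{-1}\gamma_2}_\sigma+\norm{\gamma_2^{-1}\gamma_1}_\sigma\Big).
$$
This function is Lipschitz, even and $\Gamma$-invariant. By coarse symmetry,
$$
2rP_r(v)=\Psi(x_{v_{-r}},x_{v_r})+O(1).
$$
So $r\min P_r\to\infty$, and $P_r$ is a potential for large $r$. Summing along the axis of $\gamma$ and using coarse additivity gives
$$
\ell_\sigma(\gamma)=\int_\gamma P_r+O\big(\ell_X(\gamma)/r\big)=\Big(1+O\big(1/(r\min P_r)\big)\Big)\int_\gamma P_r,
$$
uniformly in $\gamma$. The corollary follows by applying Theorem~\ref{thm:potential} to $P_r$ with $r$ large.
\end{proof}

\end{document}
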